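\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{parskip}
\usepackage[margin=1.16in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Zeros of Abelian integrals]{The sharp growth rate of the number of zeros of Abelian integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

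\begin{abstract}
The infinitesimal Hilbert sixteenth problem asks for the largest number $Z(m,n)$ of zeros of the integral of a polynomial one-form of degree $n$ over a family of ovals of a polynomial of degree $m$. We prove that
$$c\,m^3n\le Z(m,n)\le C(m^3n+m^{18}),\qquad n\ge m\ge3,$$
with absolute constants $c,C>0$. This determines $Z(m,n)$ up to a constant factor for all $n\ge m^{15}$, and shows that the optimal coefficient in the linear estimate of Petrov and Khovanskii has order $m^3$. The upper bound comes from the average number of zeros of Wronskians of Abelian integrals over random cycles. The lower bound also gives perturbed Hamiltonian systems of degree $n$ in which at least $cn^4$ limit cycles bifurcate from one period annulus.
\end{abstract}

\maketitle

\section{Introduction}

As an approach to the second part of Hilbert's sixteenth problem, Arnold \cite{Arnold} proposed to count the limit cycles that are born from the closed orbits of a polynomial Hamiltonian system. Consider
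\be\label{eq:system}
\dot x=\partial_yH+\e p,\qquad \dot y=-\partial_xH+\e q,
\ee
with $H,p,q$ real polynomials. Let $\gamma(h)\subset\{H=h\}$ be a continuous family of ovals free of critical points of $H$, with $h$ ranging over an interval. Such a family fills a \emph{period annulus}. To first order in $\e$, the displacement of the return map is the Poincar\'e--Pontryagin--Melnikov integral, or \emph{Abelian integral},
$$I(h)=\oint_{\gamma(h)}\omega,\qquad \omega=p\,dy-q\,dx .$$
See \cite{ChLi}, \cite{Ilyashenko} and \cite[Sec.~26]{IY} for background.

\begin{prob}\label{prob:main}
Estimate the largest number $Z(m,n)$ of distinct zeros of an Abelian integral $I\not\equiv0$ on one period annulus, given that $\deg H\le m$ and $\deg p,\deg q\le n$.
\end{prob}

Varchenko \cite{Var} and Khovanskii \cite{Kho} proved that $Z(m,n)$ is finite. Binyamini, Novikov and Yakovenko \cite{BNY} gave the first explicit bound, which is doubly exponential. Petrov and Khovanskii showed that the dependence on $n$ is linear,
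\be\label{eq:PK}
Z(m,n)\le a(m)\,n+b(m),
\ee
and Binyamini and Dor \cite{BD} obtained \eqref{eq:PK} with explicit coefficients that are iterated exponentials in $m$. Estimates of the correct size are known in low degree, for instance for cubic Hamiltonians \cite{HI}. A recent manuscript \cite{OpenAI} asserts the existence of a uniform bound in the full sixteenth problem.

The classical lower bounds come from counting parameters. For a generic $H$ and $n\ge m$, the integrals form a linear space whose dimension has order $mn$, so this many zeros can be prescribed, cf.~\cite{Ily69}. For limit cycles counted throughout the plane, the bound $n^2\log n$ of Christopher and Lloyd \cite{CL} was raised to $n^2\log^2n$ by Qin and Sun \cite{QS}, and to a power larger than two by Liu, Qin and Sun \cite{LQS}. Lundberg \cite{Lquartic} then constructed order $n^4$ nested limit cycles. His unperturbed system has a nonconstant integrating factor, and the zeros are produced by a moving pole of the integrand. The forms in Problem \ref{prob:main} have no such poles.

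In the current paper we find the order of $Z(m,n)$, in both variables, as soon as $n$ exceeds a fixed power of $m$. Throughout, $c$ and $C$ denote positive absolute constants whose values may change from line to line.

\subsection{Random cycles and the upper bound}

\begin{thm}[upper bound]\label{thm:upper}
For all $m\ge2$ and $n\ge1$,
$$Z(m,n)\le C\,(m^3n+m^{18}).$$
\end{thm}

The proof shares an idea with Lundberg's probabilistic study of limit cycles \cite{Lrandom}. The Melnikov integral depends linearly on its data. When the data are Gaussian, the average number of zeros is therefore determined by a covariance, through the formula of Edelman and Kostlan \cite{EK}. In \cite{Lrandom} the random object is the perturbation, and the conclusion concerns typical systems. We keep the perturbation fixed and randomize the \emph{cycle}, using the Gaussian measure given by the Hodge norm. Rolle's theorem bounds the zeros of the given integral by the zeros of Wronskians of the random ones. In this way an average yields a bound for every system.

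The Wronskian form of Rolle's theorem is due to Voorhoeve and van der Poorten \cite{VP}. It was averaged over flags by Novikov and Yakovenko \cite{NY}, who bounded oscillation by integral curvatures. Our global estimate for the covariances is a version of the Pl\"ucker formulas for associated curves \cite{Weyl}. As in \cite{BNY}, colliding critical values are separated by annuli with quasi-unipotent monodromy. The main technical point is to treat these annuli without losing a power of $m$ in the coefficient of $n$.

\subsection{A matching lower bound}

\begin{thm}[lower bound]\label{thm:lower}
For all $n\ge m\ge3$,
$$Z(m,n)\ge c\,m^3n .$$
The zeros can be taken to be changes of sign.
\end{thm}

Together the two theorems give
$$c\,m^3n\le Z(m,n)\le C\,m^3n\qquad\text{for all } m\ge3,\ n\ge m^{15}.$$
Thus the best coefficient $a(m)$ in \eqref{eq:PK} has order exactly $m^3$, which is $m^2$ times what the parameter count provides. For smaller $n$, including the case $n=m-1$, our bounds do not match.

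\begin{remark}
Take $m=n$ in Theorem \ref{thm:lower}. For small $\e$ the displacement of the return map of \eqref{eq:system} is analytic and has at least $cn^4$ changes of sign. So the quartic growth found in \cite{Lquartic} already occurs for perturbations of polynomial Hamiltonian systems, and on a single period annulus.
\end{remark}

For the proof we construct a rational function $U$ for which the sum of $x^k$ over the \emph{real} solutions of $U(x)=t$ differs from a polynomial in $t$ by a rapidly oscillating function. An oval shaped like a comb, with a tooth along each real branch, then measures this difference. Two ideas are borrowed from \cite{Lquartic}: one monomial can be reused on many scales, and a polynomial shear lowers the degree.

\subsection*{Outline of the paper}
Section \ref{sec:prelim} collects the facts we need about periods, Wronskians and analytic functions. Theorem \ref{thm:upper} is proved in Section \ref{sec:upper}. Theorem \ref{thm:lower} is proved in Section \ref{sec:lower}, which can be read independently. Section \ref{sec:concl} lists some remaining questions.

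\section{Preliminaries}\label{sec:prelim}

We write $\DD(w,\rho)$ for the open disk with center $w$ and radius $\rho$.

\subsection{Periods of a generic Hamiltonian}\label{sec:periods}

Let $m\ge4$. Call $H$ of degree $m$ \emph{generic} if its leading form is square-free and it has $(m-1)^2$ distinct complex critical values. Let $\Sigma$ be the set of these values. For $h\notin\Sigma$ the projective closure $X_h$ of $\{H=h\}$ is smooth of genus $g=(m-1)(m-2)/2$. For a cycle $\delta$ on the affine curve, transported continuously in $h$, put $I_\delta(h)=\oint_\delta\omega$. The following facts are standard \cite[Sec.~26]{IY}.

\begin{itemize}
\item[(P1)] Near $s\in\Sigma$ we have $I_\delta=A+B\log(h-s)$ with $A,B$ holomorphic. If $\delta$ has zero intersection number with the cycle vanishing at $s$, then $B=0$.
\item[(P2)] In sectors at infinity, $I_\delta(h)=O(|h|^{(n+1)/m})$.
\item[(P3)] The homology of the affine curve maps onto that of $X_h$. The kernel is generated by loops around the points at infinity. For these loops $I_\delta$ is a polynomial of degree at most $(n+1)/m$.
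\end{itemize}

\subsection{The Hodge norm}

The $L^2$ norm of harmonic forms defines a Hermitian norm on $H^1(X_h,\CC)$, on its exterior powers, and by duality on $H_1(X_h,\CC)$. Let $\lambda(h)|dh|$ be the hyperbolic metric of $\CC\setminus\Sigma$, so that $\Delta\log\lambda=\lambda^2$ and $\lambda\le2/\dist(h,\Sigma)$. The next lemma is well known. We recall the proof because the constants must not depend on $g$.

\begin{lemma}\label{lemma:hodge}
Parallel transport along a path of hyperbolic length $l$ changes the norm on $H^1$ by a factor of at most $e^{l}$. If $\xi\not\equiv0$ is a holomorphic section of $\bigwedge^jH^1$, then $\Delta\log\|\xi\|\ge-C_0\,j\lambda^2$, where $C_0$ is absolute.
\end{lemma}

\begin{proof}
Uniformize $\CC\setminus\Sigma$ by the unit disk, sending $\zeta=0$ to a given point. The period map lifts to a holomorphic map $Y$ into the Siegel disk of symmetric matrices of operator norm less than one. After a real symplectic change of flat frame, $Y(0)=0$. In a suitable flat frame the Gram matrix of the norm is $(1-S)(1+S)^{-1}$, where $S=\left(\begin{smallmatrix}0&Y\\ \overline Y&0\end{smallmatrix}\right)$. The Schwarz lemma gives $\|Y(\zeta)\|\le|\zeta|$, and the first claim follows. By Cauchy's estimates, the first two derivatives of the Gram matrix at $0$ have operator norm at most $C$. The curvature is therefore bounded by $C\lambda^2$ on $H^1$ and by $Cj\lambda^2$ on $\bigwedge^jH^1$. This gives the second claim.
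\end{proof}

\subsection{Monodromy around a long annulus}

\begin{lemma}\label{lemma:mono}
Suppose that the annulus $\{a<|h-h_0|<ae^L\}$ avoids $\Sigma$ and that $L\ge Cm^4$. Then the eigenvalues of its monodromy on $H_1(X_h,\CC)$ are roots of unity, distinct eigenvalues are at least $m^{-8}$ apart, and the Jordan blocks have size at most two.
\end{lemma}

\begin{proof}
The core circle has hyperbolic length at most $C/L$. Since the Teichm\"uller metric is the Kobayashi metric \cite{Royden}, the monodromy mapping class has translation distance at most $C/L$. Suppose that its Nielsen--Thurston decomposition has a pseudo-Anosov piece. That piece is preserved by a power of exponent at most $2g-2$, and the logarithm of its dilatation is at least $c/g$ by \cite{Penner}. The translation distance is then at least $c/g^2$, see \cite{Bers}, which is a contradiction.

Hence a power of the mapping class is a product of Dehn twists about disjoint curves. Such a product acts on homology as $1+N$ with $N^2=0$. Finally, an eigenvalue has degree at most $2g\le m^2$ over $\mathbb Q$, so its order is at most $2m^4$. This gives the separation.
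\end{proof}

\subsection{Wronskians and Rolle's theorem}

Let $f_1,\dots,f_r$ be linearly independent analytic functions. Put $W_0=1$, and let $W_j=W(f_1,\dots,f_j)$ be the Wronskian. For a function $F$ put $G_j=W(f_1,\dots,f_j,F)$, so that $G_0=F$. The classical identity
\be\label{eq:jacobi}
\left(\frac{G_{j-1}}{W_j}\right)'=\frac{W_{j-1}G_j}{W_j^2}
\ee
has the following consequence \cite{VP}. Here $\#$ counts the zeros on a compact interval with multiplicity.

\begin{lemma}\label{lemma:rolle}
If the $f_j$ are real and $F\ne0$ is a real linear combination of them, then $\#F\le r+2\sum_{j=1}^r\#W_j$.
\end{lemma}

\begin{proof}
For linearly independent real analytic $u,v$ we have $\#u\le\#(u'v-uv')+\#v+1$. To see this, cancel the common zeros and apply Rolle's theorem to $u/v$ between its poles. By \eqref{eq:jacobi} we get $\#G_{j-1}\le\#G_j+\#W_{j-1}+\#W_j+1$ as long as $G_j\not\equiv0$. At the first $j$ with $G_j\equiv0$, the function $G_{j-1}$ is a constant multiple of $W_j$.
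\end{proof}

\subsection{Gaussian multilinear forms}

The Edelman--Kostlan formula rests on the fact that the expected logarithm of a Gaussian variable is governed by its variance. We need this for multilinear forms.

\begin{lemma}\label{lemma:gauss}
Let $Q\ne0$ be a multilinear form, with complex coefficients, in $j$ independent standard real Gaussian vectors. Let $\|Q\|$ be the Euclidean norm of its coefficients. Then $\EE\,\big|\log|Q|-\log\|Q\|\big|\le Cj$.
\end{lemma}

\begin{proof}
Assume $\|Q\|=1$. Inserting the first vector leaves a form in $j-1$ vectors. Its squared norm is distributed as $\sum p_i\eta_i^2$, with $\eta_i$ standard normal, $p_i\ge0$ and $\sum p_i=1$. By concavity $\EE\log\sum p_i\eta_i^2\ge\EE\log\eta_1^2$. Induction gives $\EE\log|Q|\ge-Cj$, while $\EE\log^+|Q|\le\EE|Q|\le1$.
\end{proof}

\subsection{Two estimates from function theory}

The first is a standard form of Cartan's estimate \cite[Lecture 11]{Levin}.

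\begin{thm}[Cartan]\label{thm:cartan}
Let $F$ be holomorphic on $\DD(0,2)$, and let $A=\sup_{\DD(0,1)}|F|>0$. Suppose that $|F|\le e^KA$ with $K\ge1$. Then for each $t\ge1$ we have $|F|\ge e^{-CKt}A$ on $\DD(0,1)$, outside disks whose radii sum to at most $e^{-t}$.
\end{thm}

In particular $\int_{\DD(0,1)}(A/|F|)^{\beta}\le C$ for $\beta=c/K$. Since $\log(1+x)\le x^\beta/\beta$, it follows that
\be\label{eq:cartan}
\int_{\DD(0,1)}\log\Big(1+\frac{\eta A}{|F|}\Big)\le CK\eta^{c/K},\qquad 0<\eta\le1 .
\ee
The second estimate is \cite[Part III, Problem 206.2]{PS}.

\begin{thm}[P\'olya]\label{thm:polya}
Let $G(w)=\sum p_\alpha(w)e^{\alpha w}\not\equiv0$ be a finite sum, where the $p_\alpha$ are polynomials and the exponents $\alpha$ lie in a real interval of length $l$. Then $G$ has at most $\sum(1+\deg p_\alpha)+ly/2\pi$ zeros in a horizontal strip of height $y$.
\end{thm}

\section{Random cycles: Proof of Theorem \ref{thm:upper}}\label{sec:upper}

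\begin{proof}[Proof of Theorem \ref{thm:upper}]
We may assume $m\ge4$. Suppose that $I$ has $N$ distinct zeros. Add to $\omega$ a small multiple of $x\,dy$, whose integral does not vanish. For one choice of sign the new integral has at least $N$ changes of sign. These persist under a small perturbation of $H$, so we may assume that $H$ is generic of degree $m$. Put
$$\mu=m^2,\qquad d=\lfloor(n+1)/m\rfloor+1,\qquad M=\mu(d+\mu).$$
Then $\mu M\le C(m^3n+m^6)$. By Rolle's theorem it suffices to show that $I^{(d)}$, unless it vanishes identically, has at most $C(\mu M+\mu^9)$ real zeros outside $\Sigma$.

By (P3), the function $F_\delta=I_\delta^{(d)}$ depends only on the class of $\delta$ in $H_1(X_h,\CC)$. Thus $\delta\mapsto F_\delta(h)$ is a holomorphic section $\xi$ of the flat bundle $H^1$ over $\CC\setminus\Sigma$. Locally the $F_\delta$ form a vector space $V$, of dimension $r\le2g\le\mu$, which contains $I^{(d)}$ and is invariant under monodromy. For $1\le j\le r$ define the single-valued function
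$$\varphi_j=\log\|\xi\wedge\xi'\wedge\dots\wedge\xi^{(j-1)}\| .$$

\begin{lemma}\label{lemma:mass}
There is a signed measure $\sigma_j$ on $\CC$, with $|\sigma_j|(\CC)\le CM$, such that
$$\varphi_j(h)=\mathrm{const}+\int\log\frac{|h-a|}{1+|a|}\,d\sigma_j(a).$$
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lemma:mass}]
Near $s\in\Sigma$ choose a basis of cycles in which at most one has nonzero intersection number with the vanishing cycle. The coordinates of $\xi\wedge\dots\wedge\xi^{(j-1)}$ are Wronskians in which, by (P1), at most one column is singular. They are $O(|h-s|^{-(d+j-1)})$ in sectors. By Lemma \ref{lemma:hodge}, the norms of flat vectors grow at most like a power of $\log(1/|h-s|)$. Hence $\varphi_j\le-(d+j)\log|h-s|+O(1)$. In the same way, (P2) and Cauchy's estimates give $\varphi_j\le\log|h|+O(1)$ at infinity.

Put $\ell(h)=\sum_{s\in\Sigma}\log|h-s|$ and $u=(d+j)\ell+C_0j(\log\lambda+\ell)$. Both $u$ and $\varphi_j+u$ are subharmonic off $\Sigma$, the latter by Lemma \ref{lemma:hodge}. Both are bounded above near $\Sigma$, so they extend subharmonically to $\CC$. Both are at most $CM\log|h|+O(1)$ at infinity. Each is therefore, up to a constant, the logarithmic potential of a positive measure of mass at most $CM$.
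\end{proof}

The next two propositions bound the zeros in a region by the mass that these measures place on that region. The same mass will be used only a bounded number of times, and this is what produces the exponent three.

\begin{prop}\label{prop:disk}
Let $x\in\RR$ and $0<\rho\le\dist(x,\Sigma)/8$. If $F\in V$ is nonzero and real on $[x-\rho,x+\rho]$, then the number of its zeros there is at most
$$C\mu^2+2\sum_{j=1}^r|\sigma_j|\big(\DD(x,2\rho)\big).$$
\end{prop}

\begin{prop}\label{prop:annulus}
Let $T=C_1\mu^5$, with $C_1$ a large absolute constant, and let $L\ge2T$. Suppose that $\psi(w)=h_0+\kappa e^{\pm w}$ maps the strip $-8<\re w<L+8$ onto an annulus $\cA$ that avoids $\Sigma$. Then, for every nonzero $F\in V$, the number of zeros of $F\circ\psi$ on $[T,L/2]$ is at most
$$C\big(\mu\,|\sigma_r|(\cA)+M\big).$$
\end{prop}

We first deduce the theorem. For $x\in\RR\setminus\Sigma$, let $s$ be a nearest point of $\Sigma$ and put $\rho=|x-s|$. Call $x$ \emph{deep} if no $s'\in\Sigma$ satisfies $e^{-2T}\rho<|s'-s|<e^{2T}\rho$.

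\emph{Points that are not deep.} Partition $\RR\setminus\Sigma$ into the maximal dyadic intervals $J$ with $10|J|\le\dist(J,\Sigma)$. Their lengths are comparable to their distances from $\Sigma$, so the concentric disks of radius $2|J|$ have bounded overlap. Suppose that $J$ contains a point that is not deep. Then there are $s,s'\in\Sigma$ such that $\dist(J,s)\le C|J|$ and $|J|$ is within a factor $Ce^{2T}$ of $|s-s'|$. There are at most $C\mu^2T$ such intervals. By Proposition \ref{prop:disk} and Lemma \ref{lemma:mass}, they contain at most $C(\mu^4T+\mu M)\le C(\mu^9+\mu M)$ zeros.

\emph{Deep points.} To a deep point associate the cluster $A=\{s'\in\Sigma:|s'-s|\le e^{-2T}\rho\}$. Since $\bar s\in\Sigma$ and $|\bar s-s|\le2\rho$, we have $\bar s\in A$. For each cluster that occurs, let $h_A$ be the real part of one of its elements, and put
$$\cA_A=\Big\{h:\ 10\max_{s'\in A}|s'-h_A|<|h-h_A|<\tfrac1{10}\min_{s'\in\Sigma\setminus A}|s'-h_A|\Big\},$$
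where the minimum is $\infty$ if $A=\Sigma$. A deep point lies in the annulus of its cluster, at logarithmic distance at least $2T-5$ from both ends.

For $h\in\cA_A$, the set $A$ consists exactly of the points of $\Sigma$ within distance $2\dist(h,\Sigma)$ of $h$. So the annuli $\cA_A$ are pairwise disjoint. The clusters they surround are then nested or disjoint, and there are at most $2\mu$ of them.

Any finite set of deep points with cluster $A$ is covered by four segments $\psi([T,L/2])$ as in Proposition \ref{prop:annulus}, with $\cA\subset\cA_A$. These correspond to the two real rays from $h_A$ and the two signs in the exponent. Summing over the clusters shows that at most $C\mu M$ zeros are deep points.
\end{proof}

Both propositions rely on the same random functions. Fix $h_*\notin\Sigma$ and a basis $e_1,\dots,e_{2g}$ of $H_1(X_{h_*},\CC)$ that is orthonormal for the Hodge norm. Put
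\be\label{eq:random}
f_i=\sum_{l}\eta_{il}F_{e_l},\qquad 1\le i\le r,
\ee
where the $\eta_{il}$ are independent standard real Gaussians. Almost surely these functions form a basis of $V$. At a point $h$, the Wronskian $W_j(h)$ is a multilinear form in $j$ Gaussian vectors. Its norm is $\sqrt{j!}$ times the norm of $\xi\wedge\dots\wedge\xi^{(j-1)}$, measured in the metric transported from $h_*$. Lemmas \ref{lemma:hodge} and \ref{lemma:gauss} therefore give
\be\label{eq:Elog}
\EE\,\big|\log|W_j(h)|-\varphi_j(h)-\tfrac12\log j!\big|\le Cj
\ee
for almost every $h$ reached from $h_*$ by a path of bounded hyperbolic length.

\begin{proof}[Proof of Proposition \ref{prop:disk}]
Take $h_*=x$. Complex conjugation acts on $X_x$ and preserves the Hodge norm, so $H_1(X_x,\RR)$ is the orthogonal sum of its two eigenspaces. On the real axis $F_\delta$ is real for $\delta$ in one eigenspace, and purely imaginary for $\delta$ in the other. Multiplying the latter by $i$, we can choose the $e_l$ so that the functions \eqref{eq:random} are real.

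Let $0\le\chi\le1$ be a smooth function that equals $1$ on $\DD(x,\rho)$, is supported in $\DD(x,2\rho)$, and has $\int|\Delta\chi|\le C$. By \eqref{eq:Elog},
$$\EE\,\#W_j\le\frac1{2\pi}\,\EE\int\log|W_j|\,\Delta\chi\le\frac1{2\pi}\int\varphi_j\,\Delta\chi+Cj=\int\chi\,d\sigma_j+Cj .$$
Now take expectations in Lemma \ref{lemma:rolle}. Its left side is not random.
\end{proof}

We turn to Proposition \ref{prop:annulus}. From now on the elements of $V$ are regarded as functions of $w$ on the strip, and Wronskians are taken with respect to $w$. We need a rough local estimate first.

\begin{lemma}\label{lemma:basis}
There is a number $K$ with $\mu^4\le K\le C\mu^2M$ that has the following property. Whenever $0\le\re w_0\le L$, the space $V$ has a basis that is bounded by $1$ on $\DD(w_0,2)$ and whose Wronskian has modulus at least $e^{-K}$ at some point of $\DD(w_0,1/2)$.
\end{lemma}

\begin{proof}
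Take $h_*=\psi(w_0)$. By the Schwarz lemma, \eqref{eq:Elog} applies on the image of $\DD(w_0,4)$. On this disk each function $\log|\psi(w)-a|$ is within $C$ of a constant in $L^1$. So $\varphi_j\circ\psi$ is within $CM$ of a constant, by Lemma \ref{lemma:mass}. The change of variable multiplies $W_j$ by $(\psi')^{j(j-1)/2}$, which contributes at most $Cj^2\le CM$. Choosing a realization of \eqref{eq:random} and multiplying the $f_i$ by constants, we can therefore arrange that
\be\label{eq:L1}
\sum_{j=1}^r\int_{\DD(w_0,4)}\big|\log|W_j|\big|\le C\mu M .
\ee

On $\DD(w_0,3)$, the function $\log|W_j|$ is the sum of a harmonic function and the terms $\log|w-a|$, where $a$ runs over the zeros in $\DD(w_0,7/2)$. The size of the harmonic function and the number of zeros are at most $C$ times the $j$th integral in \eqref{eq:L1}. On the circle $|w-w_0|=R$ we have $|w-a|\ge|R-|a-w_0||$. Averaging over $R\in[2,3]$, we find a circle on which $\sum_j\max\big|\log|W_j|\big|\le C\mu M$.

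Put $u_i=W_{i-1}W_{i+1}/W_i^2$ and form the iterated integrals
$$g_j=f_1\int u_1\int u_2\cdots\int u_{j-1},$$
taken along this circle from a fixed base point. By \eqref{eq:jacobi}, the difference $g_j-f_j$ is a linear combination of $f_1,\dots,f_{j-1}$. Thus the $g_j$ form a basis of $V$ with Wronskian $W_r$. They are bounded by $e^{C\mu M}$ on the circle, and hence inside it. Divide them by this bound and use \eqref{eq:L1} for $j=r$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:annulus}]
We will approximate $F$ by an exponential polynomial with few terms and apply Theorem \ref{thm:polya}. Put $\nu=|\sigma_r|(\cA)$ and $q=K/\mu^3\ge1$. Since $\mu q\le CM$, it suffices to prove the bound $C\mu(\nu+q)$.

\emph{Step 1: comparison of norms.} Write $|F|_{w}=\sup_{\DD(w,1)}|F|$. Let $\mathbf c$ be the coefficient vector of $F\in V$ in the basis of Lemma \ref{lemma:basis}. Cramer's rule and Cauchy's estimates give
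\be\label{eq:doubling}
e^{-CK}|\mathbf c|\le|F|_{w_0}\le\sup_{\DD(w_0,2)}|F|\le\mu|\mathbf c|\le e^{CK}|F|_{w_0}.
\ee
In particular, moving $w_0$ by a unit distance within $0\le\re w_0\le L$ changes $|F|_{w_0}$ by a factor of at most $e^{CK}$.

The monodromy acts on $V$ as the shift $\mathsf SF(w)=F(w+2\pi i)$. By Lemma \ref{lemma:mono}, each $F\in V$ has an expansion
$$F(w)=\sum_\alpha(A_\alpha+B_\alpha w)e^{\alpha w}$$
with real exponents. On the generalized eigenspace of $\mathsf S$ for $e^{2\pi i\beta}$, the exponents lie in $\beta+\mathbb Z$. Define Hermitian norms on $V$ by
$$\|F\|_\tau^2=\sum_\alpha(|A_\alpha|^2+|B_\alpha|^2)e^{2\alpha\tau},\qquad 0\le\tau\le L .$$
We claim that
\be\label{eq:norms}
\big|\log\|F\|_\tau-\log|F|_\tau\big|\le C\mu K+\log(2+\tau).
\ee

By Hermite interpolation and the separation of the eigenvalues, the projection onto a generalized eigenspace is a polynomial in $\mathsf S$ of degree at most $2\mu$, with coefficients bounded by $e^{C\mu^2}$. On that eigenspace, the operator $(e^{-2\pi i\beta}\mathsf S-1)/2\pi i$ extracts the series $\sum B_\alpha e^{\alpha w}$. Iterating \eqref{eq:doubling} in the vertical direction, we see that $\sum A_\alpha e^{\alpha w}$ and $\sum B_\alpha e^{\alpha w}$, summed over $\beta+\mathbb Z$, are at most $(2+\tau)e^{C\mu K}|F|_\tau$ on the segment $[\tau,\tau+2\pi i]$. Parseval's identity gives one half of \eqref{eq:norms}. For the other half, the $L^2$ norm of $F$ on this segment is at most $C\mu(2+\tau)\|F\|_\tau$. It is at least $e^{-CK}|F|_\tau$ by Theorem \ref{thm:cartan}.

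\emph{Step 2: volume and the Wronskian.} Fix a basis of $V$, with Wronskian $W$. Let $\Psi(\tau)$ be half the logarithm of its Gram determinant for $\|\cdot\|_\tau$, and let $\Omega(\tau)$ be the mean of $\log|W|$ over $[\tau,\tau+2\pi i]$. The function $\Psi$ is convex by the Cauchy--Binet formula. The zeros of $W$ are atoms of $\sigma_r$, with mass equal to their multiplicity. By Jensen's formula, $\Omega$ is convex and its slope increases by at most $\nu$ on $[0,L]$.

The difference $\Psi(\tau)-\Omega(\tau)$ does not depend on the basis, so we evaluate it in the basis of Lemma \ref{lemma:basis} with $w_0=\tau$. Then \eqref{eq:doubling} and \eqref{eq:norms} give $|\Psi(\tau)|\le C\mu^2K+\mu\log(2+\tau)$. The subharmonic function $\log|W|$ is at most $C\mu K$ on the $1$-neighborhood of the segment, and it is at least $-K$ at a point of $\DD(\tau,1/2)$. The Riesz representation and Harnack's inequality give $|\Omega(\tau)|\le C\mu K$. Hence
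\be\label{eq:volume}
|\Psi(\tau)-\Omega(\tau)|\le C\mu^2K+\mu\log(2+\tau).
\ee
Put $\tau_1=T/2$ and $\tau_2=3L/4$. Compare $\Psi'(\tau_1)$ with the difference quotient on $[0,\tau_1]$, and $\Psi'(\tau_2)$ with the one on $[\tau_2,L]$. By \eqref{eq:volume},
\be\label{eq:v}
v:=\Psi'(\tau_2)-\Psi'(\tau_1)\le\nu+C\mu^2K/T+C\le\nu+Cq .
\ee

\emph{Step 3: truncation.} The generalized eigenspaces are mutually orthogonal for every $\tau$. So there is a basis $f_1,\dots,f_r$ of $V$ that is orthogonal for both $\|\cdot\|_{\tau_1}$ and $\|\cdot\|_{\tau_2}$, with each $f_i$ in a generalized eigenspace. Define $\Psi$ using this basis. Let $a_i\le b_i$ be the slopes of the convex function $\log\|f_i\|_\tau$ at $\tau_1$ and $\tau_2$, and put
$$\Theta(\tau)=\sum_i\log\|f_i\|_\tau-\Psi(\tau),\qquad \delta(\tau)=\min(\tau-\tau_1,\tau_2-\tau).$$
By Hadamard's inequality $\Theta\ge0$, with equality at $\tau_1$ and $\tau_2$. The signs of $\Theta'$ at these two points give
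\be\label{eq:ranges}
\sum_i(b_i-a_i)\le v .
\ee
On $[\tau_1,\tau_2]$ the convex function $\sum\log\|f_i\|_\tau$ lies below the chord of $\Psi$, so $\Theta\le v\delta$. The distance from $f_i$ to the span of the other basis vectors is at least $e^{-\Theta(\tau)}\|f_i\|_\tau$. For $F=\sum c_if_i$ it follows that
\be\label{eq:coeff}
|c_i|\,\|f_i\|_\tau\le e^{v\delta(\tau)}\|F\|_\tau .
\ee

Let $\alpha>b_i$. The coefficients of $f_i$ satisfy
$$\max(|A_\alpha|,|B_\alpha|)\,e^{\alpha\tau}\le e^{-\alpha(\tau_2-\tau)}\|f_i\|_{\tau_2}\le e^{-(\alpha-b_i)(\tau_2-\tau)}\|f_i\|_\tau ,$$
and there is a symmetric bound for $\alpha<a_i$. In each $f_i$ keep only the terms with $a_i-v-q\le\alpha\le b_i+v+q$, and let $G$ be the resulting truncation of $F=\sum c_if_i$. Summing geometric series and using \eqref{eq:coeff}, we obtain
$$|F(w)-G(w)|\le C\mu(1+|w|)\,e^{-q\delta(\re w)}\|F\|_{\re w}\qquad\text{if }\delta(\re w)\ge1 .$$
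For $\tau\in[T,L/2]$ and $w\in\DD(\tau,2)$ we have $\delta(\re w)\ge\tau/3$. Also $qT=C_1\mu^2K$. So, if $C_1$ is large, \eqref{eq:doubling} and \eqref{eq:norms} give
\be\label{eq:approx}
\sup_{\DD(\tau,2)}|F-G|\le\tau^2e^{C\mu K-q\tau/3}|F|_\tau\le e^{-q\tau/4}|F|_\tau .
\ee

\emph{Step 4: counting zeros.} By \eqref{eq:ranges}, the exponential polynomial $G$ has at most $C\mu(v+q)$ exponents, and its coefficients have degree at most one. By \eqref{eq:doubling} and \eqref{eq:norms}, the function $\log\|f_i\|_\tau$ varies by at most $C\mu K$ on $[\tau_1-1,\tau_1+1]$, so $|a_i|\le C\mu K$. The exponents of $G$ thus lie in an interval of length $C(\mu K+v+q)$. By Theorem \ref{thm:polya}, $G$ has at most $C\mu(v+q)$ zeros in the strip $|\im w|\le\mu^{-3}$.

Take a smooth function $0\le\chi\le1$ that equals $1$ on $[T,L/2]$, is supported in the $\mu^{-3}$-neighborhood of this segment, and has $|\Delta\chi|\le C\mu^6$. Then
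$$\sum_{F(w)=0}\chi(w)-\sum_{G(w)=0}\chi(w)=\frac1{2\pi}\int(\log|F|-\log|G|)\,\Delta\chi .$$
We have
$$\big|\log|F|-\log|G|\big|\le\log\Big(1+\frac{|F-G|}{|F|}\Big)+\log\Big(1+\frac{|F-G|}{|G|}\Big).$$
By \eqref{eq:doubling} and \eqref{eq:approx}, the estimate \eqref{eq:cartan} applies on $\DD(\tau,1)$ to both $F$ and $G$, with $CK$ in place of $K$ and $\eta=2e^{-q\tau/4}$. It bounds the integral of the last display over this disk by $CKe^{-c\tau/\mu^3}$. Cover the support of $\chi$ by such disks, with bounded overlap. The two sums then differ by at most $C\mu^9Ke^{-cT/\mu^3}\le Cq$.

Hence $F$ has at most $C\mu(v+q)$ zeros on $[T,L/2]$, and \eqref{eq:v} completes the proof.
\end{proof}

\section{Comb-shaped ovals: Proof of Theorem \ref{thm:lower}}\label{sec:lower}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
We start from an example in coordinates $(x,t)$ whose degree in $t$ is bounded.

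\begin{prop}\label{prop:comb}
There is an absolute constant $k_0$ such that the following holds for all integers $D\ge1$ and $k\ge k_0$. There are real polynomials $H(x,t)$ and $p(x,t)$ with
$$\deg_xH\le42D,\qquad\deg_tH\le6,\qquad\deg_xp\le k+21D,\qquad\deg_tp\le4,$$
such that $\oint p\,dx$ changes sign at least $Dk/3$ times on one period annulus of $H$.
\end{prop}

Granting this, we lower the degree by the shear used in \cite[Lemma 6]{Lquartic}. Let $m$ be large and put
$$a=\lfloor m/60\rfloor,\qquad D=a^2,\qquad k=a\lfloor n/2\rfloor .$$
In $H$ and $p$, replace each power $x^{ai+j}$ with $0\le j<a$ by $y^ix^j$, and then replace $t$ by $(y-x^a)/\eta$. The resulting polynomials $H_\eta(x,y)$ and $p_\eta(x,y)$ satisfy
$$\deg H_\eta\le49a\le m,\qquad\deg p_\eta\le n/2+26a\le n .$$
Pull back $H_\eta$ and $p_\eta\,dx$ by the diffeomorphism $(x,t)\mapsto(x,x^a+\eta t)$. As $\eta\to0$, the pullbacks converge coefficientwise to $H$ and $p\,dx$. For small $\eta$, a compact family of regular ovals persists, and so do the signs of the integral at finitely many levels. Hence $Z(m,n)\ge a^3\lfloor n/2\rfloor/3$.

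For the finitely many remaining values of $m$, take $H=x^2+y^2$ and $\omega=P(H)\,x\,dy$. A suitable polynomial $P$ gives $\lfloor(n-1)/2\rfloor$ changes of sign, which suffices after decreasing $c$.
\end{proof}

The oscillation in Proposition \ref{prop:comb} comes from the following rational function. For large $\Lambda$ define $U$ by
$$\frac1{U(x)}=\sum_{l=1}^D\frac1{5l+x\Lambda^{-l}+\Lambda^lx^{-1}} .$$
It has degree at most $2D$ and a simple pole at infinity. As $\Lambda\to\infty$,
\be\label{eq:scales}
U(\Lambda^lz)\longrightarrow5l+z+z^{-1}\qquad\text{locally uniformly on }\CC\setminus\{0\}.
\ee
Put $b=5D+5$. For $|t|\le b+2$ and large $\Lambda$, the limit \eqref{eq:scales} accounts for all the solutions of $U(x)=t$, two on each scale $\Lambda^l$.

Let $S(t)$ be the sum of $x^k$ over all complex solutions of $U(x)=t$. After clearing denominators, this equation has a constant leading coefficient, and its other coefficients are affine in $t$. By Newton's identities, $S$ is a real polynomial of degree at most $k$. For real $t$, let $S_\RR(t)$ be the sum over the real solutions only. Define
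$$w_h(t)=|t|\sqrt{(h-t^2)_+}\,,\qquad J(h)=\int_\RR w_h(t)\big(S_\RR(t)-S(t)\big)\,dt .$$

\begin{lemma}\label{lemma:osc}
If $k\ge k_0$ and $\Lambda$ is large enough, then $J$ changes sign at least $Dk/3$ times on $(1,b^2)$.
\end{lemma}

\begin{proof}
The difference $S-S_\RR$ is the sum over the nonreal solutions. In the limit \eqref{eq:scales}, the two solutions on the $l$th scale are nonreal exactly when $t=5l+2\cos\phi$ with $0<\phi<\pi$, and then $z=e^{\pm i\phi}$.

Let $h=(5l+2\cos\theta)^2$ with $\pi/4\le\theta\le3\pi/4$. On the support of $w_h$, the solutions on the scales above $l$ are real. The scales below $l$ contribute $o(\Lambda^{lk})$. By dominated convergence,
\be\label{eq:Jlimit}
-\Lambda^{-lk}J(h)\longrightarrow4\int_\theta^\pi w_h(5l+2\cos\phi)\sin\phi\,\cos k\phi\,d\phi
=l^{3/2}\int_\theta^\pi u(\phi)\sqrt{\phi-\theta}\,\cos k\phi\,d\phi .
\ee
The amplitude $u$ defined by this equation is smooth on $[\theta,\pi]$, and each of its derivatives is bounded uniformly in $l$ and $\theta$. Moreover $u(\theta)\ge c$ and $u(\pi)=0$. The endpoint expansion of a Fourier integral \cite[Sec.~2.8]{Erdelyi} shows that the last integral in \eqref{eq:Jlimit} equals
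$$\Gamma(3/2)\,u(\theta)\,k^{-3/2}\cos(k\theta+3\pi/4)+O(k^{-2}),$$
with an absolute constant in the error term.

For $k\ge k_0$ this has alternating signs at the points $\theta$ where the cosine equals $\pm1$. There are at least $k/2-1$ such points for each $l$. Now choose $\Lambda$ so large that $-J$ has the same signs at all of these finitely many levels.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:comb}]
Fix $\Lambda$ as in Lemma \ref{lemma:osc}, and fix finitely many levels that witness the changes of sign. We will approximate $2J$ at these levels by a multiple of an Abelian integral. The parameters $\kappa$, $x_0$, $\e$, $\delta$ below are chosen in this order.

\emph{Step 1: removing the folds.} By \eqref{eq:scales}, the real critical points of $U$ in the compact set $\{|U|\le b+2\}$ are $2D$ nondegenerate points $x_i$, one near each of the points $\pm\Lambda^l$. Their critical values have modulus less than $b$. For small $\kappa>0$ put
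$$\widetilde U(x)=U(x)-\kappa\sum_{i=1}^{2D}\frac{\sign U''(x_i)}{(x-x_i)^2},\qquad X=\{x\in\RR:|\widetilde U(x)|\le b+1\}.$$
On a small fixed punctured neighborhood of $x_i$, the derivative of the $i$th added term has the same sign as $U'$, and it dominates the derivatives of the other added terms. Outside these neighborhoods $\widetilde U-U$ is small in $C^1$. So $X$ is a compact subset of $\{|U|\le b+2\}$ on which neither $\widetilde U'$ nor $U'$ vanishes. Each component of $X$ is mapped by $\widetilde U$ monotonically onto $[-b-1,b+1]$.

For $1\le h\le b^2$ define
$$J_\kappa(h)=\int_Xw_h(\widetilde U(x))\,x^k|U'(x)|\,dx-\int_\RR w_h(t)S(t)\,dt .$$
Dominated convergence and the substitution $t=U(x)$ show that $J_\kappa(h)\to J(h)$ as $\kappa\to0$.

\emph{Step 2: the polynomials.} Write $\widetilde U=A/Q$ and $U'=R_1/R_2$ in lowest terms. Then $A,Q$ have degree at most $6D$, and $R_1,R_2$ have degree at most $4D$. Put
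$$F_1=A(x)-tQ(x),\qquad F_2=x-x_0-t,\qquad P=tF_1F_2,\qquad \Gamma=\{P=0\}.$$
In the strip $|t|\le b+1$, the curve $\Gamma$ consists of the $x$-axis, the graph of $\widetilde U$ over $X$, and a segment of the line $F_2=0$. We call the components of the graph and this segment the \emph{teeth}. Each tooth crosses the axis once, transversally. Take $x_0$ so large that $F_2<0$ on the graph over $X$ and that $R_1R_2QF_1$ has a constant sign $\varsigma$ on the segment. The teeth are then disjoint, and $R_1R_2Q$ does not vanish on them.

Define
\begin{gather*}
B=t^2+\e x^2,\qquad E=(R_1R_2Q)^2+\e,\qquad H=B+\delta^{-2}EP^2,\\
f=-t^2\Big(x^kR_1^2Q^2F_2+\varsigma\,S(x-x_0)R_1R_2QF_1\Big),\qquad p(x,t)=-\int_0^tf(x,t')\,dt' .
\end{gather*}
These polynomials have the stated degrees, and $d(p\,dx)=f\,dx\wedge dt$.

\emph{Step 3: the period annulus.} Let $\e$ be small. On each tooth, $B<1$ for $|t|\le1/2$, and $B$ has positive derivative with respect to $|t|$ for $|t|\ge1/2$. Hence $\Gamma_h=\Gamma\cap\{B\le h\}$ is a tree for $1\le h\le b^2$. All of its singular points, and all critical points of $B|_\Gamma$ on it, lie in $\{B<1\}$.

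Choose a closed topological disk $N$ that contains $\Gamma_{b^2}$ in its interior and contains no further singular points of $\Gamma$ or critical points of $B|_\Gamma$. We can take $N$ so small that the \L ojasiewicz inequality $|\nabla(EP^2)|\ge c'(EP^2)^\vartheta$ holds on it, for some $c'>0$ and $0<\vartheta<1$.

At a critical point of $H$ in $N$ we have $\nabla(EP^2)=-\delta^2\nabla B$. So $\delta^{-2}EP^2\to0$ at such points as $\delta\to0$. They can accumulate only at singular points of $\Gamma$ or at critical points of $B|_\Gamma$. Thus, for small $\delta$, all critical values of $H$ in $N$ are less than $1$. Since $B$ is proper, we also have $\{H\le b^2\}\subset N$.

For $1\le h\le b^2$, let $\Omega_h$ be the component of $\{H\le h\}$ that contains $\Gamma_h$. A hole in $\Omega_h$ would lie in $N$ and contain a local maximum of $H$ with value greater than $h$. So $\Omega_h$ is a disk, and the ovals $\partial\Omega_h$ form one period annulus.

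\emph{Step 4: the integral.} Near a smooth point of $\Gamma_h$, the region $\Omega_h$ is the thin tube $|P|\le\delta\sqrt{(h-B)/E}$. Near a crossing point, its horizontal width at height $t$ is $O(\delta/|t|)$, while $f=O(t^2)$. Small neighborhoods of the crossings and of the tips therefore contribute an arbitrarily small multiple of $\delta$ to $\iint f$. By Stokes' theorem,
\be\label{eq:tube}
\lim_{\delta\to0}\frac1\delta\oint_{\partial\Omega_h}p\,dx=2\int_{\Gamma_h}\frac{f\sqrt{h-B}}{\sqrt E\,|\nabla P|}\,ds ,
\ee
where $ds$ is arc length. The axis contributes nothing, because $f$ vanishes there.

Now let $\e\to0$, so that $B\to t^2$ and $\sqrt E\to|R_1R_2Q|$ uniformly on the teeth. On the graph of $\widetilde U$ we have $ds/|\nabla P|=dx/|tF_2Q|$, and the integrand tends to $w_h(t)\,x^k|R_1/R_2|\,dx$. On the segment we have $ds/|\nabla P|=dt/|tF_1|$, and the integrand tends to $-w_h(t)S(t)\,dt$. The right side of \eqref{eq:tube} thus tends to $2J_\kappa(h)$.

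Choosing $\kappa$, then $\e$, then $\delta$ small enough, we find that $\oint_{\partial\Omega_h}p\,dx$ has the sign of $J$ at each of the chosen levels.
\end{proof}

\section{Future Directions and Open Problems}\label{sec:concl}

\subsection{Equal degrees}
When the Hamiltonian field and its perturbation have the same degree, our results give $cn^4\le Z(n+1,n)\le Cn^{18}$. We have not tried to optimize the exponent $18$. The method has a natural limit at $n^6$, because the masses in Lemma \ref{lemma:mass} are bounded only by $Cm^4$ even when $d$ is bounded.

\begin{prob}
Does $Z(m,n)\le Cm^3n$ hold in the whole range $n\ge m$?
\end{prob}

\subsection{Several period annuli}
A Hamiltonian of degree $m$ can have order $m^2$ period annuli, and our construction uses only one of them.

\begin{prob}
For $n$ large compared with $m$, find the order of the total number of isolated zeros of $\oint\omega$ on all the period annuli of $H$.
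\end{prob}

\subsection{Generic Hamiltonians}
The Hamiltonians of Section \ref{sec:lower} are close to very degenerate ones, and they depend on $n$. It would be interesting to know the largest number of zeros, over all forms of degree $n$, for a Hamiltonian drawn from one of the Gaussian ensembles considered in \cite{Lrandom}.

\begin{thebibliography}{99}

\bibitem{Arnold} V.~I. Arnold (ed.), \emph{Arnold's Problems}, Springer and PHASIS, 2004.

\bibitem{Bers} L.~Bers, An extremal problem for quasiconformal mappings and a theorem by Thurston, \emph{Acta Math.} 141 (1978), 73--98.

\bibitem{BD} G.~Binyamini and G.~Dor, A uniform version of the Petrov--Khovanskii theorem, arXiv:1108.1846.

\bibitem{BNY} G.~Binyamini, D.~Novikov and S.~Yakovenko, On the number of zeros of Abelian integrals, \emph{Invent. Math.} 181 (2010), 227--289.

\bibitem{ChLi} C.~Christopher and C.~Li, \emph{Limit Cycles of Differential Equations}, Birkh\"auser, 2007.

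\bibitem{CL} C.~J. Christopher and N.~G. Lloyd, Polynomial systems: a lower bound for the Hilbert numbers, \emph{Proc. Roy. Soc. London Ser. A} 450 (1995), 219--224.

\bibitem{EK} A.~Edelman and E.~Kostlan, How many zeros of a random polynomial are real?, \emph{Bull. Amer. Math. Soc.} 32 (1995), 1--37.

\bibitem{Erdelyi} A.~Erd\'elyi, \emph{Asymptotic Expansions}, Dover, 1956.

\bibitem{HI} E.~Horozov and I.~D. Iliev, Linear estimate for the number of zeros of Abelian integrals with cubic Hamiltonians, \emph{Nonlinearity} 11 (1998), 1521--1537.

\bibitem{Ily69} Yu.~Ilyashenko, The origin of limit cycles under perturbation of the equation $dw/dz=-R_z/R_w$, where $R(z,w)$ is a polynomial, \emph{Math. USSR-Sb.} 7 (1969), 353--364.

\bibitem{Ilyashenko} Yu.~Ilyashenko, Centennial history of Hilbert's 16th problem, \emph{Bull. Amer. Math. Soc.} 39 (2002), 301--354.

\bibitem{IY} Yu.~Ilyashenko and S.~Yakovenko, \emph{Lectures on Analytic Differential Equations}, Amer. Math. Soc., 2008.

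\bibitem{Kho} A.~G. Khovanskii, Real analytic manifolds with the property of finiteness, and complex Abelian integrals, \emph{Funct. Anal. Appl.} 18 (1984), 119--127.

\bibitem{Levin} B.~Ya. Levin, \emph{Lectures on Entire Functions}, Amer. Math. Soc., 1996.

\bibitem{LQS} J.~Liu, C.~Qin and X.~Sun, A power lower bound for the Hilbert numbers of planar polynomial vector fields, arXiv:2611.37789.

\bibitem{Lrandom} E.~Lundberg, Limit cycle enumeration in random vector fields, arXiv preprint, July 2020.

\bibitem{Lquartic} E.~Lundberg, A quartic lower bound for the Hilbert number, arXiv:2612.01169.

\bibitem{NY} D.~Novikov and S.~Yakovenko, Integral curvatures, oscillation and rotation of spatial curves around affine subspaces, \emph{J. Dynam. Control Systems} 2 (1996), 157--191.

\bibitem{OpenAI} OpenAI, Uniform bounds for planar polynomial limit cycles, preprint, September 2026, github.com/openai/math.

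\bibitem{Penner} R.~C. Penner, Bounds on least dilatations, \emph{Proc. Amer. Math. Soc.} 113 (1991), 443--450.

\bibitem{PS} G.~P\'olya and G.~Szeg\H o, \emph{Problems and Theorems in Analysis I}, Springer, 1972.

\bibitem{QS} C.~Qin and X.~Sun, Hierarchical Melnikov realization: logarithmic factor improvement to Hilbert number lower bounds, arXiv:2610.12218.

\bibitem{Royden} H.~L. Royden, Automorphisms and isometries of Teichm\"uller space, in \emph{Advances in the Theory of Riemann Surfaces}, Ann. of Math. Studies 66, 1971, 369--383.

\bibitem{Var} A.~N. Varchenko, Estimate of the number of zeros of an Abelian integral depending on a parameter and limit cycles, \emph{Funct. Anal. Appl.} 18 (1984), 98--108.

\bibitem{VP} M.~Voorhoeve and A.~J. van der Poorten, Wronskian determinants and the zeros of certain functions, \emph{Indag. Math.} 37 (1975), 417--424.

\bibitem{Weyl} H.~Weyl, \emph{Meromorphic Functions and Analytic Curves}, Ann. of Math. Studies 12, 1943.

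\end{thebibliography}

\end{document}
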